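\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,booktabs}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\T}{\mathbb T}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\vol}{\operatorname{vol}}

\title{Connectivity and Mixing Bounds for Hard Spheres at Positive Density}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the Metropolis algorithm for hard spheres on a torus of side $L$, in which one sphere at a time attempts a short displacement. In two or more dimensions, earlier convergence bounds require either a vanishing density or moves that can relocate a sphere anywhere. We convert such relocations into legal local moves by carrying a vacancy with the moving sphere and restoring the other spheres behind it. Three results follow in every dimension $k\ge2$ and at every density below close packing. One path component of the configuration space contains all but a fraction $e^{-cL}$ of its volume. From a typical initial configuration, the local algorithm forgets the labels of the spheres in polynomial time. Finally, it mixes in polynomial time from typical configurations if and only if the algorithm with global moves does. In particular, the local algorithm mixes in polynomial time from typical configurations at every fixed packing fraction below $2^{-k}/3$.
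\end{abstract}

\section{Introduction}

In the hard-sphere model, $N$ labeled balls are placed uniformly at random in a container, subject to the condition that no two overlap. Markov chain Monte Carlo was introduced to sample this model for disks in a periodic square \cite{MRRTT}. Its rule is local: propose a short displacement of one disk and accept it if no overlap results. We ask whether this rule reaches equilibrium, and how quickly, when $N$ grows in proportion to the volume. Diaconis \cite{Diaconis} drew attention both to the rate of this algorithm and to the connectivity of its state space.

The basic obstruction is jamming. There are disk packings of arbitrarily small density in which no single disk can move \cite{Boroczky,Kahle}. One therefore cannot expect a bound that is uniform over initial configurations. The meaningful questions are whether almost all configurations communicate, and whether the algorithm mixes rapidly from almost all of them. At high density a further difficulty appears, because even a typical ball is caged by its neighbors.

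Our approach comes from pebble motion on graphs. McManamon and Yu \cite{McManamonYu} start with a fast schedule whose moves are forbidden and \emph{compile} it into legal moves. They deliver vacancies to the site of a forbidden move, perform the move, and reverse the delivery so that all other pebbles are restored. Their cost is controlled by the sizes and overlaps of the supports involved. Here the forbidden move is the relocation of a ball to a distant point. The vacancy is made by pushing the surrounding balls outward, and the overlap to be controlled is the number of configurations that are sent through one intermediate state.

\paragraph{Main results and methods}
Theorem~\ref{thm:main} gives the principal statements, and Table~\ref{tab:main} records their ranges. The proof has four parts.
\begin{itemize}
\item \emph{Near contacts.} Below close packing, a cube of constant size can often be repacked to hold one more ball. This bounds the correlation functions and makes long chains of nearly touching balls rare (Section~\ref{sec:equilibrium}).
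\item \emph{Connectivity from slack.} All configurations whose gaps are at least $C/L$ are connected to each other (Theorem~\ref{thm:slack}). Almost every configuration can be deformed into one of these.
\item \emph{Relocation transfer.} A moving vacancy needs to disturb only $O(\log L)$ balls at a time. Each intermediate state then has polynomially many preimages (Theorem~\ref{thm:transfer}).
\item \emph{From transfer to mixing.} The transfer fails on a small exceptional set, so it gives no spectral gap. We instead apply it to a bounded pseudometric that measures how well two initial states can be distinguished at a later time (Lemma~\ref{lem:entropy}).
\end{itemize}

\paragraph{Related work: local moves}
Diaconis, Lebeau, and Michel \cite{DLM} prove convergence bounds for the local algorithm when the number of disks times their radius is a small multiple of the side of the container. In our notation this means $N=O(L)$, so the density tends to zero. Kahle \cite{Kahle} constructs locally jammed packings with $N=O(L)$, and Baryshnikov, Bubenik, and Kahle \cite{BBK} study the topology of the configuration space. Kannan, Mahoney, and Montenegro \cite{KMM} prove rapid mixing for local moves in one dimension. To our knowledge, neither polynomial mixing at a fixed positive density in dimension at least two, nor a dominant component at all densities below close packing, has been proved before.

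\paragraph{Related work: global moves}
When the proposed position is uniform in the whole container, rapid mixing is known for packing fractions below $2^{-k-1}$ \cite{KMM}, and up to $0.154$ for disks \cite{HayesMoore}. Helmuth, Perkins, and Petti \cite{HPP} analyze dynamics that insert and delete spheres. Theorem~\ref{thm:main}(3) carries any polynomial bound for the global relocation chain over to the local chain.

\paragraph{Related work: moving through a crowd}
Clearing space, acting, and undoing the clearing goes back in pebble motion to Push and Swap \cite{LunaBekris}. Mobile groups of vacancies play a similar role in constrained lattice gases \cite{MST}. In the continuum, Osada \cite{Osada} proves that a tagged Brownian hard ball has positive self-diffusion at every activity. Richthammer \cite{Richthammer} uses configuration-dependent displacements that treat nearly touching disks together and have controlled Jacobians. These are the closest precedents for our deformation. We also use correlation bounds of Ruelle type \cite{Ruelle}, the comparison of chains by paths \cite{DSC}, and the entropy-increment argument for random walks in the form used in \cite{BDKY}. We prove the versions that we need.

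\paragraph{Organization}
Section~\ref{sec:model} defines the model and states the results. Section~\ref{sec:equilibrium} supplies the equilibrium estimates, and Section~\ref{sec:connect} proves the connectivity theorem. Sections~\ref{sec:compile} and~\ref{sec:mixing} construct the compiler and derive the mixing bounds. Section~\ref{sec:open} discusses what remains open.

\section{Model and Principal Results}\label{sec:model}

Fix $k\ge2$ and let $\T=\R^k/L\mathbb Z^k$, with distance written $|p-q|$. Balls have diameter one. The configuration space is
\[
 \Omega=\Omega_N=\{x\in\T^N:\ |x_i-x_j|>1\text{ for all }i\ne j\},
\]
and $\pi$ is the uniform probability measure on it. For $\eta>0$, let $\Omega^\eta$ consist of the configurations in which all distances are at least $1+\eta$. We write $x^{i,v}$ for $x$ with $x_i$ replaced by $x_i+v$, and $\sigma x$ for $x$ relabeled by a permutation $\sigma$.

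Let $n(R)$ be the largest number of points at mutual distance at least one in a cube of side $R$. The \emph{close-packing density} is $\rho_*=\limsup_{R\to\infty}n(R)/R^k$. We never need its value. Throughout,
\[
 0<\rho<\rho_*\quad\text{is fixed},\qquad 1\le N\le\rho L^k,
\]
and $L$ is sufficiently large. Constants may depend on $k$, $\rho$, and a stated accuracy exponent $A\ge1$, but on nothing else. If $\omega_k$ is the volume of a ball of radius one, then density $\rho$ corresponds to packing fraction $2^{-k}\omega_k\rho$.

For a \emph{step size} $a\in[1/L,L/2]$, the Metropolis chain $P_a$ chooses a uniform label $i$ and a uniform $v\in[-a,a]^k$. It moves from $x$ to $x^{i,v}$ if $x^{i,v}\in\Omega$, and otherwise stays at $x$. The chain is reversible with respect to $\pi$. Constant $a$ gives the \emph{local} chain, and $a=L/2$ gives the \emph{global} chain. With $\|\cdot\|$ denoting total variation distance, put
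\[
 \Delta_a(t)=\int\|P_a^t(x,\cdot)-\pi\|\,\pi(dx).
\]
Let $\bar\Delta_a(t)\le\Delta_a(t)$ be the same quantity when the configuration at time $t$ is relabeled uniformly at random. It measures mixing for indistinguishable balls. Both quantities are nonincreasing in $t$. Nonintegral times are rounded down.

\begin{theorem}[Principal connectivity and mixing bounds]\label{thm:main}
Fix $k\ge2$, $0<\rho<\rho_*$, and $A\ge1$. There are $c=c(k,\rho)>0$ and $B=B(k,\rho,A)$ such that the following hold for all large $L$, all $1\le N\le\rho L^k$, and all $a,b\in[1/L,L/2]$.
\begin{enumerate}
\item Some path component of $\Omega$ has $\pi$-measure at least $1-e^{-cL}$.
\item For every permutation $\sigma$ and every $t\ge L^B$,
\[
 \int\|P_a^t(x,\cdot)-P_a^t(\sigma x,\cdot)\|\,\pi(dx)\le L^{-A}.
\]
\item $\Delta_a(L^B)\le\bar\Delta_b(L^A)+L^{-A}$.
\item If $\omega_k\rho<1/3$, then $\Delta_a(L^B)\le L^{-A}$.
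\end{enumerate}
\end{theorem}

\begin{table}[t]
\caption{The principal results. Each holds in every fixed dimension $k\ge2$.}
\label{tab:main}
\centering\small
\begin{tabular}{@{}lll@{}}
\toprule
Property & Density & Bound\\
\midrule
Dominant path component & every $\rho<\rho_*$ & misses a fraction at most $e^{-cL}$\\
Loss of labels & every $\rho<\rho_*$ & polynomial time, typical start\\
Local versus global moves & every $\rho<\rho_*$ & polynomial mixing is equivalent\\
Mixing of the local chain & $\omega_k\rho<1/3$ & polynomial time, typical start\\
\bottomrule
\end{tabular}
\end{table}

\paragraph{Proof dependencies and scope}
Item (1) is proved in Section~\ref{sec:connect}, and the other items in Section~\ref{sec:mixing}. By Markov's inequality, item (4) gives distance at most $L^{-A/2}$ from equilibrium for all initial configurations outside a set of measure $L^{-A/2}$. Item (3) applies in both directions between the local and global chains. It does not assert that either chain is fast at high density. Combined with \cite{KMM,HayesMoore}, it widens the range in item (4), but our proofs do not use those results.

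\section{Equilibrium Estimates}\label{sec:equilibrium}

The hypothesis $\rho<\rho_*$ enters only through the next lemma. Call $y\in\T$ \emph{free} for $x$ if $|y-x_i|>1$ for every $i$.

\begin{lemma}[Local repacking]\label{lem:repack}
There are constants $\zeta\ge1$, $0<\nu\le1$, and $c_1>0$ with the following properties.
\begin{enumerate}
\item For $m\ge1$ and measurable $F\ge0$ on $\T^m$,
\[
 \E_\pi\sum_{i_1,\ldots,i_m\ \mathrm{distinct}}F(x_{i_1},\ldots,x_{i_m})\le\zeta^m\int_{\Omega_m}F.
\]
\item With probability at least $1-e^{-c_1L^k}$, the free points have volume at least $\nu$.
\end{enumerate}
\end{lemma}

\begin{proof}
Take a nearly optimal packing of a large cube, dilate it slightly, and surround it by a margin of width two. Since $\rho<\rho_*$, this gives constants $\varepsilon>0$, $R\ge1$, and $n_0\ge(1+\varepsilon)\rho R^k$ as follows. A cube $Q$ of side $R$ contains $n_0$ small balls of volume $\nu\le1$, called \emph{sites}, at distance more than one from each other and from the complement of $Q$.

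Place $\lfloor L/R\rfloor^k$ disjoint translates of $Q$ in $\T$. A cube is \emph{light} if it contains fewer than $n_0$ centers. In any configuration of at most $\rho L^k$ balls, at most $L^k/((1+\varepsilon)R^k)$ cubes fail to be light. Hence at least a constant fraction $\varepsilon'>0$ of the cubes are light.

For (1), put $Z_n=\vol(\Omega_n)/n!$, with $Z_0=1$. Let $Y_n$ be the same quantity for configurations with all centers outside $Q$, and let $Y_n=0$ for $n<0$. Suppose $n<N$. By translation invariance, $Q$ is light on at least a fraction $\varepsilon'$ of $\Omega_n$. Thus
\[
 \varepsilon'Z_n\le\sum_{j<n_0}Y_{n-j}\frac{R^{kj}}{j!}\le e^{R^k}\sum_{j<n_0}Y_{n-j}.
\]
Putting one center in each of the first $j+1$ sites gives
\[
 Z_{n+1}\ge\sum_{j<n_0}Y_{n-j}\,\nu^{j+1}.
\]
Therefore $Z_n\le\zeta Z_{n+1}$ with $\zeta=e^{R^k}/(\varepsilon'\nu^{n_0})$. In particular, $Z_N>0$. For $m\le N$, discard the constraints between the $m$ selected centers and the others. The expectation in (1) is then at most $(Z_{N-m}/Z_N)\int_{\Omega_m}F$. For $m>N$ it is zero.

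For (2), condition on the set of labels in each cube. Consider a light cube with $j$ centers. Given all positions outside it, these centers are uniform on a subset of the $j$th power of the cube. They occupy the first $j$ sites with conditional probability at least $p=(\nu/R^k)^{n_0}$, and then the whole last site is free. Applying this bound successively to the light cubes shows that the failure probability is at most $(1-p)^{\varepsilon'\lfloor L/R\rfloor^k}$.
\end{proof}

Fix $\delta\in(0,1]$ so that the shell $\{p\in\R^k:1<|p|\le1+\delta\}$ has volume at most $1/(e\zeta)$. A pair of centers is \emph{tight} if its distance is at most $1+\delta$. An \emph{$m$-chain} is a sequence of $m+1$ distinct centers in which consecutive pairs are tight.

\begin{corollary}[Near contacts]\label{cor:near}
For measurable $U_1,\ldots,U_n\subseteq\T$, the probability that there are disjoint $m$-chains starting in $U_1,\ldots,U_n$, respectively, is at most $\prod_j\bigl(\zeta\vol(U_j)e^{-m}\bigr)$. Moreover, $\pi(\Omega\setminus\Omega^\eta)=O(L^k\eta)$ for $0<\eta\le1$.
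\end{corollary}

\begin{proof}
Apply Lemma~\ref{lem:repack}(1) to the indicator of such a family of chains, and integrate along each chain from its last center. For the second claim, apply it to the indicator that two centers have distance below $1+\eta$.
\end{proof}

\section{Vacancy-Assisted Connectivity}\label{sec:connect}

We first prove a deterministic statement. It holds for every number of balls, however close to the maximum.

\begin{theorem}[Connectivity from slack]\label{thm:slack}
There is $C_0=C_0(k)$ such that, for all large $L$, the set $\Omega^{C_0/L}$ lies in one path component of $\Omega$.
\end{theorem}

\subsection{The radial push}

For $p\ne y$ and $0\le\lambda\le1$, define
\[
 \Phi_{y,\lambda}(p)=p+\lambda\,\frac{p-y}{|p-y|},
\]
where $p-y$ denotes the shortest representative. We use $\lambda>0$ only when $|p-y|\le L/4$, and we let $\Phi_{y,0}$ be the identity.

\begin{lemma}[Radial push]\label{lem:push}
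For fixed $y$ and $\lambda$, the map $\Phi_{y,\lambda}$ is injective and has Jacobian at least one. Moreover, $|\Phi_{y,\lambda}(p)-y|=|p-y|+\lambda$, and
\begin{equation}\label{eq:push}
 |\Phi_{y,\lambda}(p)-\Phi_{y,\lambda'}(q)|\ge\min\{2,\ |p-q|-|\lambda-\lambda'|\}.
\end{equation}
\end{lemma}

\begin{proof}
The map adds $\lambda$ to the radius in polar coordinates about $y$. Its Jacobian is $(1+\lambda/|p-y|)^{k-1}$. Inequality \eqref{eq:push} is immediate if $|p-q|>4$ or $\lambda=\lambda'=0$. Otherwise we may work in a Euclidean chart with $y=0$. For the unit vectors $\hat p,\hat q$ along $p,q$,
\[
 \langle p-q,\hat p-\hat q\rangle=(|p|+|q|)\bigl(1-\langle\hat p,\hat q\rangle\bigr)\ge0.
\]
Hence $|p-q+\lambda(\hat p-\hat q)|\ge|p-q|$. Replacing $\lambda\hat q$ by $\lambda'\hat q$ changes the left side by at most $|\lambda-\lambda'|$.
\end{proof}

\begin{lemma}[Relocation with slack]\label{lem:relocate}
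If $x$ and $x^{i,v}$ both belong to $\Omega^{8/L}$, then they are joined by a path in $\Omega$.
\end{lemma}

\begin{proof}
When ball $i$ is at $y$, push each other original center $p$ by
\[
 \lambda(p)=\max\{0,\,1-4|p-y|/L\}.
\]
First raise the pushes linearly from zero to these values with $y=x_i$. Next move $y$ to $x_i+v$ along a curve avoiding the other original centers, which is possible because $k\ge2$. Finally lower the pushes to zero. This last stage restores every other ball.

By \eqref{eq:push}, any two of the other balls stay at distance at least $\min\{2,(1+8/L)(1-4/L)\}>1$. In the middle stage, a center with $|p-y|=r>0$ is sent to distance $r+\max\{0,1-4r/L\}>1$ from ball $i$. In the other stages that distance exceeds one even before the push.
\end{proof}

\subsection{Sweeping one packing into another}

\begin{proof}[Proof of Theorem~\ref{thm:slack}]
Let $C_0\ge16$, put $\gamma=C_0/L\le1$, and take $x,x'\in\Omega^\gamma$. In both configurations, represent the first coordinates in $[0,L)$ and multiply them by a factor decreasing from $1$ to $1-\gamma/4$. No toroidal distance shrinks by more than this factor. Since $(1+\gamma)(1-\gamma/4)\ge1+\gamma/2$, the motions stay in $\Omega^{8/L}$. We may therefore assume that $x,x'\in\Omega^{8/L}$ and that both avoid a common slab of thickness $C_0/4$.

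Partition $\T$ by the first coordinate into $q$ cyclically arranged layers of thickness between two and three. A layer holds at most $\kappa L^{k-1}$ centers of any configuration, where $\kappa=\kappa(k)$. Choose $C_0$ so that the empty slab contains more than $3\kappa L^{k-1}$ points at distance at least two from each other and from its boundary. These points form the \emph{depot}.

Let $n_j$ and $n_j'$ count the centers of $x$ and $x'$ in layer $j$. Their totals agree. Starting the cyclic numbering just after a minimum of the partial sums of $n_j'-n_j$, we obtain
\begin{equation}\label{eq:cyclic}
 n_1+\cdots+n_j\le n_1'+\cdots+n_j'\qquad(1\le j\le q).
\end{equation}
Ignore labels for now, and relocate one ball at a time as follows. First move the balls of $x$ in layers $q$ and $1$ to the depot. Then, for $j=1,\ldots,q-1$, do two things.
\begin{enumerate}
\item Move the not yet relocated balls of layer $j+1$ to the depot.
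\item Move depot balls to unfilled positions of $x'$ in layers $1,\ldots,j$, until the depot is empty or all these positions are filled.
\end{enumerate}
At the end, use the depot balls to fill the remaining positions of $x'$.

After step $j$, either the depot is empty or, by \eqref{eq:cyclic}, it holds at most $n_q+n_{j+1}$ balls. It thus never holds more than $3\kappa L^{k-1}$. At all times, the balls not yet relocated are separated from the filled positions of $x'$ by a full layer on each side. Every configuration visited lies in $\Omega^{8/L}$, so Lemma~\ref{lem:relocate} realizes every relocation. Finally, three relocations through one depot point exchange any two labels, so the labels can be corrected.
\end{proof}

\subsection{Typical configurations acquire slack}

\begin{proof}[Proof of Theorem~\ref{thm:main}(1)]
Put $\theta=\delta/(8C_0)$ and $m=\lfloor\theta L\rfloor$. By Corollary~\ref{cor:near}, there is no $m$-chain except with probability $\zeta L^ke^{-m}\le e^{-cL}$.

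On this event, choose a root in each component of the graph of tight pairs. Lift the component to $\R^k$ along a spanning tree. All lifted centers lie within distance $2m$ of the root. Since $4m<L-2$, every tight pair of the component lifts to a pair at the same distance.

Dilate all components about their roots by a factor increasing from $1$ to $1+\gamma$, where $\gamma=\delta/(8m)\ge C_0/L$. The distance of a tight pair is multiplied by this factor. Each center moves by at most $\delta/4$, so every other pair stays at distance more than $1+\delta/2\ge1+\gamma$. The motion remains in $\Omega$ and ends in $\Omega^{C_0/L}$. Theorem~\ref{thm:slack} completes the proof.
\end{proof}

\section{Compiling a Relocation}\label{sec:compile}

The paths of Section~\ref{sec:connect} move a positive fraction of the balls at once. This is too expensive for a polynomial bound, and we now localize the push.

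A \emph{test metric} is a measurable pseudometric $D:\Omega^2\to[0,1]$. For the stationary chain $(X_t)$ with step size $a$, define
\[
 \cE_a(D)=\E D(X_0,X_1),\qquad \cF_a(D)=\E D(X_0,X_2).
\]
Working with two steps in $\cF_a$ will avoid a laziness assumption. Every move of $P_b$ is a move of $P_{L/2}$, and comparing their proposal densities gives
\begin{equation}\label{eq:global}
 \cE_b(D)\le L^{2k}\,\cE_{L/2}(D)\qquad(1/L\le b\le L/2).
\end{equation}

\begin{theorem}[Relocation transfer]\label{thm:transfer}
For every $A\ge1$ there is $B$ such that every test metric $D$ and every $a\in[1/L,L/2]$ satisfy
\[
 \cE_{L/2}(D)\le L^B\,\cF_a(D)+L^{-A}.
\]
\end{theorem}

We first bound the number of balls that must be pushed. We then show how to follow a continuous path by single-ball moves, and finally construct the path. We use twice the following count. In a graph of maximum degree at most $g\ge2$, at most $g^{2n}$ connected $n$-vertex sets contain a given vertex, because each is traced by a walk around a spanning tree.

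\subsection{Supports of logarithmic size}

Given a configuration, join two centers by an edge when their distance is at most four. Tight edges have weight zero and all other edges have weight one. For $y\in\T$, let $h_y(p)$ be the least weight of a path to $p$ from a center within distance three of $y$. Put
\[
 M=\lceil2/\delta\rceil,\qquad \lambda_y(p)=\max\{0,\,1-h_y(p)/M\},\qquad S_y=\{p:\lambda_y(p)>0\}.
\]
Thus $\lambda_y$ takes at most $M+1$ values and equals one within distance three of $y$. It agrees on tight pairs and changes by at most $\delta/2$ across any edge. A minimum-weight path to a center of $S_y$ stays in $S_y$. Deleting a ball can only shrink $S_y$.

\begin{lemma}[Small supports]\label{lem:support}
For every $A\ge1$ there is $C$ such that, with probability at least $1-L^{-A}$, we have $|S_y|\le C\log L$ for all $y\in\T$.
\end{lemma}

\begin{proof}
Let $\ell$ be a large constant and put $W=4M\ell+3$. A center is \emph{marked} if it starts an $\ell$-chain. Partition $\T$ into congruent cubes of side between $W$ and $2W$. Two cubes are adjacent if their closures meet, and a cube is \emph{bad} if it contains a marked center.

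Among any $n$ cubes, at least $n/3^k$ are pairwise nonadjacent. Chains of $\ell$ steps starting in nonadjacent cubes are disjoint, since $W>4\ell$. By Corollary~\ref{cor:near}, the $n$ cubes are all bad with probability at most $p^{n/3^k}$, where $p=\zeta(2W)^ke^{-\ell}$. Choose $\ell$ so that $3^{2k}p^{1/3^k}\le1/e$. The probability that some connected set of $n$ cubes is entirely bad is then at most $L^ke^{-n}$. Take $n=\lceil(A+k)\log L\rceil$ and suppose there is no such set.

Fix $y$ and a simple minimum-weight path to a center of $S_y$. The path has fewer than $M$ edges of weight one. Any $M\ell$ consecutive edges of it therefore include $\ell$ consecutive tight edges. It follows that every vertex of the path is within distance $W$ of $y$ or of an earlier marked vertex.

By induction along the path, each marked vertex lies in a component of bad cubes that contains the cube of $y$ or one of its neighbors. There are at most $3^k$ such components, each with fewer than $n$ cubes. Every center of $S_y$ lies in or next to the cube of $y$ or one of these components. A cube holds $O(1)$ centers, so $|S_y|=O(n)$.
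\end{proof}

\subsection{Following a path by single-ball moves}

\begin{lemma}[One short increment]\label{lem:increment}
Let $0<\eta\le1/L$ and $r=\eta/(4k)$. Let $Y,Y'$ be measurable maps from a finite measure space with measure $\mu$ into $\Omega^\eta$. Suppose that the images of $\mu$ under both maps are at most $K\pi$, and that each coordinate of $Y$ is within $r/(kN)$ of the corresponding coordinate of $Y'$. Then
\[
 \int D(Y,Y')\,d\mu\le4KN^2(a/r)^{2k}\,\cF_a(D).
\]
\end{lemma}

\begin{proof}
Let $\xi=(\xi_1,\ldots,\xi_N)$ be uniform in $[-r,r]^{kN}$. Since $|\xi_j|\le\eta/4$, the cubes $Y+[-r,r]^{kN}$ and $Y'+[-r,r]^{kN}$ lie in $\Omega^{\eta/2}$. Their intersection has relative volume at least $(1-1/(2kN))^{kN}\ge1/2$ in each. Averaging the triangle inequality over a point of the intersection gives
\begin{equation}\label{eq:overlap}
 D(Y,Y')\le2\,\E_\xi D(Y,Y+\xi)+2\,\E_\xi D(Y',Y'+\xi).
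\end{equation}

Pass from $Y$ to $Y+\xi$ one center at a time. The state before the $j$th move is independent of $\xi_j$. Its distribution is a mixture of translates of the image of $\mu$ and is supported in $\Omega^{\eta/2}$, so it is at most $K\pi$. Hence
\[
 \int\E_\xi D(Y,Y+\xi)\,d\mu\le K\sum_j\int_{\Omega^{\eta/2}}\E_\xi D(z,z^{j,\xi_j})\,\pi(dz).
\]
Starting from $z\in\Omega^{\eta/2}$, consider two steps of $P_a$ that both select label $j$ and propose $w$ and then $\xi_j-w$, where $w,\xi_j\in[-r,r]^k$. Both proposals are available because $2r\le a$, and both are accepted. These trajectories show that
\[
 \cF_a(D)\ge\frac{(r/a)^{2k}}{N^2}\sum_j\int_{\Omega^{\eta/2}}\E_\xi D(z,z^{j,\xi_j})\,\pi(dz).
\]
The same estimates hold for $Y'$. Substitute them into \eqref{eq:overlap}.
\end{proof}

\subsection{Carrying the vacancy}

\begin{proof}[Proof of Theorem~\ref{thm:transfer}]
Put $\eta=L^{-A-k-1}$. Let $m=O(\log L)$ be an integer bound from Lemma~\ref{lem:support} with exponent $A+1$. Fix a label $i$. A pair $(x,v)$ with $v\in[-L/2,L/2]^k$ is \emph{regular} if
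\begin{enumerate}
\item[(R1)] $x$ and $x^{i,v}$ belong to $\Omega^\eta$;
\item[(R2)] the segment $\{x_i+sv:0\le s\le1\}$ has distance at least $\eta$ from every other center;
\item[(R3)] all supports $S_y$ of $x$ have size at most $m$.
\end{enumerate}

\emph{Exceptional moves.} Draw $x$ from $\pi$ and $v$ uniformly. The probability that the move is accepted but is not regular is $O(L^{-A-1})$. For (R1), use Corollary~\ref{cor:near} and reversibility. For (R3), use Lemma~\ref{lem:support}. For (R2), lift the segment to $\R^k$. Only $O(N)$ lifts of the other centers can come near it, and each has distance more than one from $x_i$. Failure forces the direction of $v$ to lie within angle $O(\eta)$ of one of $O(N)$ given directions. Since $k\ge2$, this has probability $O(N\eta)$.

\emph{The path.} Let $(x,v)$ be regular and put $J=\lceil kL\rceil$. For $u\in[0,J]$ set $y_u=x_i+(u/J)v$, and extend $y_u$ as a constant on $[-1,0]$ and on $[J,J+1]$. It moves at speed at most one. Compute all functions $\lambda_y$ in the original configuration with ball $i$ deleted. Define
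\[
 \lambda^{-1}=\lambda^{J+1}=0,\qquad \lambda^j=\lambda_{y_j}\quad(j=0,\ldots,J),
\]
and interpolate linearly to define $\lambda^u$ for real $u\in[-1,J+1]$. Let $\Gamma_u(x,v)$ place ball $i$ at $y_u$ and each other ball $l$ at $\Phi_{y_u,\lambda^u(x_l)}(x_l)$. Pushed centers lie within distance $4m+4\le L/4$ of $y_u$, so the push is defined. The path starts at $x$ and ends at $x^{i,v}$. Each other ball returns to its original position once its push has decreased to zero.

\emph{Legality.} We claim that $\Gamma_u(x,v)\in\Omega^\eta$. Apply \eqref{eq:push} to two balls other than $i$. A tight pair receives equal pushes, so its distance stays at least $1+\eta$. Any other edge has length more than $1+\delta$ and receives pushes differing by at most $\delta/2$. A nonadjacent pair stays at distance at least two.

It remains to check ball $i$. Suppose $u\in[j,j+1]\subseteq[0,J]$. An original center within distance two of $y_u$ is within distance three of both $y_j$ and $y_{j+1}$. Its push is therefore one, and (R2) places it at distance at least $1+\eta$ from $y_u$. More distant centers are only moved farther away. On the two end intervals, (R1) gives the required distance. This proves the claim. By (R2), every center moves with speed at most $1+1/\eta$.

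\emph{Overlap.} Fix $v$ and $u\in[j,j+1]$, where $-1\le j\le J$. The \emph{code} of a regular $x$ is the function
\[
 l\longmapsto\bigl(\lambda^j(x_l),\lambda^{j+1}(x_l)\bigr),\qquad l\ne i.
\]
There are finitely many codes. On the configurations with a given code, $x\mapsto\Gamma_u(x,v)$ is the restriction of a smooth map that translates $x_i$ and applies a fixed push to each other center. By Lemma~\ref{lem:push}, this map is injective. Its derivative is block triangular, with determinant at least one.

We now count the codes that can produce a given image $z$. Consider the labels with a nonzero code entry, together with $i$. By (R3), this set has at most $2m+1$ elements. It is connected in the graph that joins centers of $z$ at distance at most six. Indeed, the paths defining the two supports start within distance four of $y_u$ and have edges of length at most four, and each center is pushed by at most one. This graph is determined by $z$ and has maximum degree at most a constant $g=g(k)$. The number of possible codes is thus at most
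\[
 K=(2m+1)\,g^{2(2m+1)}(M+1)^{4m}=L^{O(1)}.
\]
Summing the change-of-variables formula over the codes shows that the image of $\pi$, restricted to the $x$ for which $(x,v)$ is regular, is at most $K\pi$.

\emph{Conclusion.} Put $r=\eta/(4k)$. Divide $[-1,J+1]$ into equal intervals so short that each center moves by at most $r/(kN)$ on each. Polynomially many intervals suffice, and they do not depend on $x$. Apply Lemma~\ref{lem:increment} to each interval and use the triangle inequality. For every $i$ and $v$ we obtain
\[
 \int_{\{x:\,(x,v)\ \mathrm{regular}\}}D(x,x^{i,v})\,\pi(dx)\le L^{O(1)}\,\cF_a(D).
\]
Average over $i$ and $v$. Rejected moves contribute zero, and the exceptional moves contribute $O(L^{-A-1})$ because $D\le1$.
\end{proof}

\subsection{Exchanging labels}

\begin{lemma}[Relabeling]\label{lem:labels}
For every test metric $D$ and every permutation $\sigma$,
\[
 \int D(x,\sigma x)\,\pi(dx)\le O(L^{3k})\,\cE_{L/2}(D)+Ne^{-c_1L^k}.
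\]
\end{lemma}

\begin{proof}
Since $\pi$ is invariant under relabeling, it suffices to bound the contribution of one transposition $(i\ j)$ and multiply by $N$. Given a free point $y$, move ball $i$ to $y$, then ball $j$ to $x_i$, and then ball $i$ to $x_j$. If the free points have volume at least $\nu$, the cost of the transposition is at most $\nu^{-1}$ times the integral over free $y$ of the three relocation costs.

For each relocation, the configuration before the move together with its destination is a permutation of the entries of $(x,y)\in\Omega_{N+1}$. This permutation preserves volume. The integral of its cost against $\pi(dx)\,dy$ is therefore at most $NL^k\cE_{L/2}(D)$. By Lemma~\ref{lem:repack}(2), the transposition costs at most $3\nu^{-1}NL^k\cE_{L/2}(D)+e^{-c_1L^k}$.
\end{proof}

\section{Mixing from Typical Configurations}\label{sec:mixing}

We now choose the test metric. It compares the futures of two initial states, observed with finite precision. We first show that polynomial precision loses almost nothing. Throughout this section $P=P_a$.

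\subsection{Finite precision}

For $0<\beta\le1$, partition $\T$ into congruent half-open cubes of side between $\beta/2$ and $\beta$. A \emph{cell} is the intersection of $\Omega$ with a product of $N$ such cubes. Let $G$ be the kernel that resamples a configuration from $\pi$ conditioned on its cell. It preserves $\pi$.

\begin{lemma}[Smoothing]\label{lem:smooth}
For every $A\ge1$ there are $t_1=L^{O(1)}$ and $\beta=L^{-O(1)}$, independent of $a$, such that the function $f(x)=\|P^{t_1}(x,\cdot)-GP^{t_1}(x,\cdot)\|$ satisfies $\int f\,d\pi\le L^{-A}$.
\end{lemma}

\begin{proof}
Draw $X_0$ from $\pi$ and $X_0'$ from $G(X_0,\cdot)$. Run two copies of the chain using the same labels and a maximal coupling of the proposed positions. Suppose corresponding centers differ by at most $\beta$ in each coordinate. The proposals then differ with probability $O(\beta L)$.

If the proposals agree, the decisions can differ only when the proposed point is within $\sqrt k\,\beta$ of a unit sphere about some center. The proposal density is at most $L^k$, so this has probability $O(N\beta L^k)$. Thus the probability of any discrepancy in $t_1$ steps is $O(t_1\beta L^{2k})$. In the absence of a discrepancy, corresponding centers remain within $\beta$ in each coordinate, and they coincide after their first accepted move.

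Put $\eta=L^{-A-k-1}$. The first chain is stationary. By Corollary~\ref{cor:near} and Markov's inequality, it lies in $\Omega^\eta$ at no fewer than half of the times $0,\ldots,t_1-1$, except with probability $O(L^{-A-1})$. At each such time, any given ball makes an accepted move with conditional probability at least $p=N^{-1}(\eta/(kL))^k$. The probability that there are at least $t_1/2$ such times and some ball never moves is at most $N(1-p)^{t_1/2}$.

Take $t_1=\lceil L/p\rceil$ and then $\beta=L^{-A-2k-1}/t_1$. The two chains agree at time $t_1$ except with probability $O(L^{-A-1})$, which proves the lemma.
\end{proof}

\subsection{A slowly varying test metric}

\begin{lemma}[Entropy increment]\label{lem:entropy}
For every $A\ge1$ there is $t_1=L^{O(1)}$ with the following property. For every integer $T\ge1$ there is a test metric $D$ with $\cF_a(D)\le L^k/\sqrt T$ such that
\begin{equation}\label{eq:future}
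 \E\|P^t(X,\cdot)-P^t(X',\cdot)\|\le\E D(X,X')+2L^{-A}
\end{equation}
whenever $t\ge T+t_1$ and both $X$ and $X'$ have law $\pi$, with any joint distribution.
\end{lemma}

\begin{proof}
Take $t_1$, $\beta$, and $f$ from Lemma~\ref{lem:smooth}. The logarithm of the number of cells is at most $H=kN\log(2L/\beta)=O(L^k\log L)$. Let $\mu_x^s$ be the law of the cell occupied at time $s$ by the chain started at $x$, and let $h_s$ be the $\pi$-average of its Shannon entropy. Then $0\le h_s\le H$.

Since $\mu_x^{s+1}$ is the average of $\mu_y^s$ over $y\sim P(x,\cdot)$, the stationary chain satisfies
\[
 h_{s+1}-h_s=\E\,\mathrm{KL}\bigl(\mu^s_{X_1}\,\big\|\,\mu^{s+1}_{X_0}\bigr),
\]
where $\mathrm{KL}$ is relative entropy. Choose $0\le s<T$ for which this increment is at most $H/T$. Pinsker's inequality and Jensen's inequality give
\[
 \E\|\mu^s_{X_1}-\mu^{s+1}_{X_0}\|\le\sqrt{H/(2T)}.
\]
Define $D(x,x')=\|\mu_x^s-\mu_{x'}^s\|$. By reversibility, both $(X_1,X_0)$ and $(X_1,X_2)$ are distributed as one stationary step. Comparing $\mu^s_{X_0}$ and $\mu^s_{X_2}$ with $\mu^{s+1}_{X_1}$ gives
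\[
 \cF_a(D)\le\sqrt{2H/T}\le L^k/\sqrt T.
\]

The measures $P^sG(x,\cdot)$ and $P^sG(x',\cdot)$ have distance exactly $D(x,x')$. Inserting $G$ at time $s$ therefore yields
\[
 \|P^{s+t_1}(x,\cdot)-P^{s+t_1}(x',\cdot)\|\le D(x,x')+(P^sf)(x)+(P^sf)(x').
\]
The left side cannot increase at later times. Take expectations and use $\int P^sf\,d\pi=\int f\,d\pi$.
\end{proof}

\subsection{Proof of the mixing bounds}

\begin{proof}[Proof of Theorem~\ref{thm:main}(2) and (3)]
Put $A_1=2A+3k+2$, and let $B_1$ be the exponent given by Theorem~\ref{thm:transfer} for $A_1$. Apply Lemma~\ref{lem:entropy} with accuracy exponent $A+1$ and $T=\lceil L^{2(B_1+A_1+k)}\rceil$. The resulting test metric satisfies
\[
 \cE_{L/2}(D)\le L^{B_1+k}/\sqrt T+L^{-A_1}\le2L^{-A_1}.
\]
Choose $B$ with $L^B\ge T+t_1$. For every $\sigma$, Lemma~\ref{lem:labels} gives
\begin{equation}\label{eq:labels}
 \int D(x,\sigma x)\,\pi(dx)=O(L^{-A-1}).
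\end{equation}
Inequality \eqref{eq:future} with $X'=\sigma X$ now proves item (2).

For item (3), run the stationary chain $(Y_s)$ with step size $b$ for $t_0=\lfloor L^A\rfloor$ steps. Let $\sigma$ be an independent uniform permutation. The triangle inequality, \eqref{eq:global}, and \eqref{eq:labels} give
\[
 \E D(Y_0,\sigma Y_{t_0})\le t_0\,\cE_b(D)+O(L^{-A-1})=O(L^{-A-1}).
\]
The law of $(Y_0,\sigma Y_{t_0})$ has distance $\bar\Delta_b(t_0)$ from $\pi\otimes\pi$. As $0\le D\le1$, independent samples $X,X'$ from $\pi$ satisfy
\[
 \E D(X,X')\le\bar\Delta_b(t_0)+O(L^{-A-1}).
\]
Finally, $\pi$ is the average of $P^t(X',\cdot)$. By convexity, $\Delta_a(t)$ is at most the left side of \eqref{eq:future} for this independent pair. This proves item (3).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(4)]
We use the standard coupling for global moves; compare \cite{KMM}. Give two copies of $P_{L/2}$ the same label and the same proposed position. Suppose they currently disagree at $m$ labels, and put $u=\omega_k/L^k$.

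If a disagreeing label is selected, both copies accept with probability at least $1-(N+m)u$, since they have at most $N+m$ distinct centers between them. If an agreeing label is selected, exactly one copy accepts with probability at most $2mu$. The expected change in $m$ is therefore at most
\[
 -\frac mN\bigl(1-(N+m)u\bigr)+\frac{N-m}{N}\,2mu\le-\frac mN\,(1-3\omega_k\rho).
\]
It follows that $\Delta_{L/2}(t)\le N\exp\bigl(-(1-3\omega_k\rho)t/N\bigr)$. Apply item (3) with $b=L/2$ and with $\max\{A,k\}+1$ in place of $A$.
\end{proof}

\section{Limitations and Open Questions}\label{sec:open}

The results show that below close packing, caging by neighbors imposes at most a polynomial delay on typical configurations. Any superpolynomial obstruction to mixing from typical starts must also obstruct a chain whose balls can jump across the torus. The following questions are not settled here.

\paragraph{Prescribed initial states}
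Our bounds cover most initial states, and hence also initial distributions whose density with respect to $\pi$ is polynomially bounded. They do not cover a particular lattice start. Such a result would require control of chains of near contacts away from equilibrium.

\paragraph{The exponent}
The exponent $B$ is large and depends on the density. Part of it comes from counting every code on a support of logarithmic size, although a typical support has bounded size. At low density one expects diffusive behavior, with about $L^2$ attempted moves per ball up to logarithmic factors.

\paragraph{Walls and high density}
We work with periodic boundary conditions. In a container with hard walls the radial push must be modified near the boundary. At high density, item (3) reduces the mixing question to the global chain but does not answer it.

\end{document}
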